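\documentclass[reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\roman*)}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\din}{d_{\mathrm{inn}}}
\newcommand{\dout}{d_{\mathrm{out}}}
\newcommand{\qin}{q_{\mathrm{inn}}}
\newcommand{\qout}{q_{\mathrm{out}}}

\title{Inner distance and mixed Hodge structures of complex germs}
\author{Claude}
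\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,0)$ be a complex analytic germ of any dimension, with arbitrary singularities. We prove that, up to bounded factors, the inner distance of $X$ becomes the modulus of a monomial with rational exponents on a resolution of $X\times X$. It follows that Lipschitz normal embedding can be tested on holomorphic arcs and, for algebraic germs, is invariant under Galois conjugation. Our main application is that the moderately discontinuous cohomology of a complex algebraic germ, for the inner or the outer metric, carries a functorial mixed Hodge structure. In particular, the fast cycles of any given rate form a mixed Hodge substructure of the homology of the link.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,0)\subset(\C^N,0)$ be a reduced complex analytic germ. It carries two distances: the \textit{outer distance} $\dout(x,y)=|x-y|$, and the \textit{inner distance} $\din(x,y)$, which is the infimum of the lengths of the paths in $X$ from $x$ to $y$. The first one is the modulus of an ideal, the ideal of the diagonal of $X\times X$. The second one is the solution of a variational problem, and has no visible relation with holomorphic functions.

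For surfaces such a relation is given by the \textit{inner rates}, which are rational numbers attached to the exceptional curves of a resolution. They underlie the bilipschitz classification of Birbrair, Neumann and Pichon \cite{BNP} and the valuative theory of Belotto da Silva, Fantini and Pichon \cite{BFP}; see \cite{Che,NN} for recent developments, which also concern surfaces. In higher dimension the general tools come from real geometry. Kurdyka and Orro \cite{KO} showed that $\din$ is comparable to a subanalytic function. Fern\'andez de Bobadilla, Heinze, Pe Pereira and Sampaio \cite{FHPS} attached to a subanalytic germ and a rate $b\geq 1$ its \textit{moderately discontinuous homology}, a Lipschitz invariant which does not distinguish points at distance $o(|x|^b)$.

These tools do not use the complex structure, and this leaves two problems. The first is to describe the inner distance by holomorphic data in every dimension. The second concerns Hodge theory. The outer moderately discontinuous groups interpolate between the homology of the link of $X$ and that of the link of its tangent cone. Both ends carry a mixed Hodge structure. Is the same true at every rate, and for the inner metric? We solve the first problem for all analytic germs, and the second for all algebraic germs. As far as we know, the second was not known even for surfaces.\\

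Here are the statements. We write $h_1\asymp h_2$ if $K^{-1}h_2\leq h_1\leq Kh_2$ for some constant $K>0$ near the point under consideration.

\begin{theorem}[Theorem \ref{monomial}]\label{thmA}
Let $(X,0)$ be a reduced complex analytic germ of positive dimension, and let $X$ be a small representative. There exist a resolution $\pi:W\longrightarrow X\times X$, a simple normal crossing divisor $E=\bigcup_v E_v$ on $W$ and rational numbers $q_v\geq0$ such that, near every point of $W$,
$$\din\circ\pi\asymp\prod_v|z_v|^{q_v},$$
where $z_v$ is a local equation of $E_v$.
\end{theorem}

The germ $(X,0)$ is \textit{Lipschitz normally embedded} (LNE) if $\din\asymp\dout$. Birbrair and Mendes \cite{BMe} characterized this property by real arcs. For normal surfaces, Neumann, Pedersen and Pichon \cite{NPP} characterized it by complex curves. Theorem \ref{thmA} gives the following, with no restriction on the dimension or on the singularities.

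\begin{corollary}\label{corB}
Let $X$ be a complex analytic set and $0\in X$.
\begin{enumerate}
\item The points at which $X$ is not LNE form a closed complex analytic subset of $X$.
\item The germ $(X,0)$ is LNE if and only if $\din(x(t),y(t))\asymp\dout(x(t),y(t))$ for each pair of holomorphic arcs $x,y:(\C,0)\longrightarrow(X,0)$.
\item If $X\subset\C^N$ is algebraic and $\sigma$ is a field automorphism of $\C$, then $(X,0)$ is LNE if and only if the conjugate germ $(X^\sigma,0)$ is LNE.
\end{enumerate}
\end{corollary}

Let $d$ be $\din$ or $\dout$. We denote by $H^k_b(X,d)$ the dual of the $k$-th moderately discontinuous homology group of rate $b$, with rational coefficients (Definition \ref{MD}), and by $L$ the link of $(X,0)$.

\begin{theorem}\label{thmC}
Let $(X,0)$ be a germ of complex algebraic variety and let $b\geq1$ be rational. Each $H^k_b(X,d)$ carries a canonical mixed Hodge structure, and the following maps are morphisms of mixed Hodge structures:
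\begin{enumerate}
\item the map $H^k_b(X,d)\longrightarrow H^k(L,\Q)$;
\item the maps $H^k_{b'}(X,d)\longrightarrow H^k_b(X,d)$ for rational $1\le b'\leq b$, and $H^k_b(X,\dout)\longrightarrow H^k_b(X,\din)$;
\item the map $f^*:H^k_b(X',d)\longrightarrow H^k_b(X,d)$ induced by any holomorphic map $f:(X,0)\longrightarrow(X',0)$ between algebraic germs such that $|f(x)|\asymp|x|$.
\end{enumerate}
\end{theorem}

The condition $|f(x)|\asymp|x|$ is the one required in \cite{FHPS} for $f^*$ to be defined. By $(iii)$, the structure depends only on the analytic type of $(X,0)$. It is therefore defined for every isolated analytic singularity, since these are algebraic \cite[Theorem 3.8]{Art}. Non-isolated analytic germs which are not isomorphic to algebraic ones are covered by Theorem \ref{thmA}, but not by Theorem \ref{thmC}.

Cycles of the link which shrink faster than linearly are the basic obstruction to a germ being metrically conical \cite{BF,BNP}. Call a class of $H_k(L,\Q)$ \textit{$b$-fast} if it vanishes in the moderately discontinuous homology of rate $b$.

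\begin{corollary}\label{corD}
Let $(X,0)$ and $b$ be as in Theorem \ref{thmC}. For either metric, the $b$-fast classes form a mixed Hodge substructure of $H_k(L,\Q)$. If $(X,0)$ is an isolated weighted homogeneous singularity of pure dimension $n$, this subspace has even dimension when $k<n$ is odd, and when $k\geq n$ is even.
\end{corollary}

The closest earlier result we know is due to Steenbrink and Zucker \cite{SZ}, who related the polar filtration of the Milnor fiber of a plane curve to its mixed Hodge structure.

The proof of Theorem \ref{thmA} follows the connected components of $X\cap B(x,\rho)$ as $\rho$ grows. Using the ramification loci of finite projections, we show that they can merge only near finitely many radii, which are read on the Taylor coefficients at $x$ of finitely many holomorphic functions. The inner distance is always comparable to $|x-y|$ or to one of these radii. Being continuous, it cannot pass from one to another once they have been separated by blowups. The use of a finite set of directions of projection goes back to Mostowski \cite{Mos}, and finiteness statements of a similar kind over non-archimedean fields can be found in \cite{HL}. For Theorem \ref{thmC} we build an algebraic version of Milnor's join construction \cite{Mil}. Theorem \ref{monomial} shows that it is a neighborhood of an algebraic set, to which the Hodge theory of punctured neighborhoods \cite{Dur,DS} applies.

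\tableofcontents

\section{Inner distance and normalization}\label{section1}

This section collects some classical facts. All analytic spaces are reduced, $(X,0)$ has positive dimension, and $B(x,\rho)$ denotes an open Euclidean ball. Two points are \textbf{joined} in an analytic space if they lie in the same connected component or, equivalently, in the same path component. If $I=(g_1,\dots,g_s)$ is an ideal we put $|I|=\max_i|g_i|$. Up to $\asymp$, this function does not depend on the generators.

\begin{prop}[\cite{Kur,KO}]\label{pancake}
The intersection of $X$ with a small closed ball centered at $0$ is a finite union of compact sets $X_1,\dots,X_l$ with the following property: there is a constant $K$ such that any two points $x,y\in X_i$ are the ends of a path in $X_i$ of length at most $K|x-y|$. Moreover there are $K',\alpha>0$ such that, near $0$,
\begin{equation}\label{holder}
\din(x,y)\leq K'|x-y|^{\alpha}.
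\end{equation}
\end{prop}

In particular $\din$ is continuous. Also $\din(x,0)\asymp|x|$, because every $X_i$ which comes close enough to $0$ contains $0$.

\begin{lemm}\label{delta}
For $x,y\in X$ near $0$, let $\delta(x,y)$ be the infimum of the $\rho$ such that $x$ and $y$ are joined in $X\cap B(x,\rho)$. Then $\delta\asymp\din$.
\end{lemm}

\begin{proof}
Clearly $|x-y|\leq\delta(x,y)\leq\din(x,y)$. Suppose that $x$ and $y$ lie in a connected subset $\Gamma$ of $X\cap B(x,\rho)$. The sets $\Gamma\cap X_i$ form a finite closed cover of $\Gamma$. Hence there is a chain of at most $l$ steps from $x$ to $y$ in $\Gamma$, in which consecutive points lie in a common $X_i$. Thus $\din(x,y)\leq 2lK\rho$.
\end{proof}

\begin{defi}
Let $W$ be an analytic space, $E\subset W$ a nowhere dense analytic subset and $\nu:W^\nu\longrightarrow W$ the normalization. The sections of $\nu_*\cO_{W^\nu}$ which belong to $\cO_W$ outside $E$ form a coherent $\cO_W$-algebra. Its analytic spectrum $\widetilde W$ is the \textbf{normalization of $W$ along $E$}.
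\end{defi}

The map $\widetilde W\longrightarrow W$ is finite, and it is an isomorphism over $W\setminus E$. We still write $E$ for the preimage of $E$.

\begin{lemm}\label{connected}
If $U\subset\widetilde W$ is open and connected, then $U\setminus E$ is connected.
\end{lemm}

\begin{proof}
The characteristic function of a component of $U\setminus E$ is holomorphic and bounded. It therefore extends to the normalization of $U$, and by the definition of $\widetilde W$ it is holomorphic on $U$. It is idempotent and $U$ is connected, so it is constant.
\end{proof}

\section{Scales of a finite morphism}\label{section2}

We now locate the radii at which the connected components of $X\cap B(x,\rho)$ can change. The induction requires us to treat all finite morphisms to $\C^N$, and not only embeddings.

\begin{defi}\label{scale}
Let $F\in\cO_{\C^N,0}$ be nonzero, of order $n$ at $0$. For $x$ near $0$ write $F(x+u)=\sum_kF_k(x;u)$, where $F_k$ is homogeneous of degree $k$ in $u$, and put
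$$a_k(x)=\max_{|u|=1}|F_k(x;u)|.$$
A number $\rho>0$ is a \textbf{scale of $F$ at $x$} if the maximum of the numbers $a_k(x)\rho^k$, $0\leq k\leq n$, is attained for at least two values of $k$.
\end{defi}

Note that $a_n$ is bounded below by a positive constant near $0$. If $p$ is an orthogonal projection onto a subspace and $G$ is a function on that subspace, the scales of $G\circ p$ at $x$ are those of $G$ at $p(x)$.

\begin{lemm}\label{cylinder}
Let $F\in\cO_{\C^N,0}$ be nonzero. There exist a finite set $\Xi$ of unit vectors, with $F|_{\C\xi}\not\equiv0$ for all $\xi\in\Xi$, and constants $0<\kappa<1\le C$ and $\varepsilon>0$, with the following property. Suppose that $|x|<\varepsilon$, that $0<s_1\leq s_2<\varepsilon$, and that $[s_1/C,Cs_2]$ contains no scale of $F$ at $x$. Then there is $\xi\in\Xi$ such that
\begin{equation}\label{nozero}
F(x+v+\tau\xi)\neq0\qquad\text{whenever}\quad v\in\xi^\perp,\quad s_1\leq|\tau|\leq s_2,\quad|v|\leq\kappa|\tau|.
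\end{equation}
\end{lemm}

\begin{proof}
A homogeneous polynomial which vanishes at all unit vectors $\xi$ with $F_n(0;\xi)\neq0$ is zero. By finite dimensionality, there are a finite set $\Xi$ of such vectors and $c>0$ such that
$$\max_{\xi\in\Xi}|P(\xi)|\geq 2c\max_{|u|=1}|P(u)|$$
for all homogeneous $P$ of degree at most $n$. Choose $\kappa$ so small that, for all such $P$ and all $\xi\in\Xi$, we have $|P(\xi+w)-P(\xi)|\leq c\max_{|u|=1}|P(u)|$ when $|w|\leq\kappa$.

By hypothesis, a single index $k\leq n$ maximizes $a_k(x)\rho^k$ on the whole interval $[s_1/C,Cs_2]$. Comparing with the left end of the interval if $i<k$, and with the right end if $i>k$, we get
$$a_i(x)\rho^i\leq C^{-1}a_k(x)\rho^k\qquad(i\leq n,\ i\neq k,\ s_1\leq\rho\leq s_2).$$
Take $\xi\in\Xi$ with $|F_k(x;\xi)|\geq2ca_k(x)$. Let $u=v+\tau\xi$ be as in \eqref{nozero} and put $\rho=|\tau|$, so that $|u|\leq2\rho$. Then $|F_k(x;u)|\geq ca_k(x)\rho^k>0$. The other terms of degree at most $n$ contribute at most $n2^nC^{-1}a_k(x)\rho^k$. The Taylor remainder is $O(\rho^{n+1})$, hence at most a constant times $\varepsilon a_n(x)\rho^n\leq\varepsilon a_k(x)\rho^k$. So $F(x+u)\neq0$ if $C$ is large and $\varepsilon$ is small.
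\end{proof}

Let $\Omega\subset\C^N$ be an open neighborhood of $0$ and let $\varphi:Y\longrightarrow\Omega$ be a finite morphism, that is, a proper holomorphic map with finite fibers. We put
$$Y(x,\rho)=\varphi^{-1}\big(B(x,\rho)\big).$$

\begin{prop}\label{gap}
There exist a finite family $\mathcal F$ of nonzero elements of $\cO_{\C^N,0}$ and constants $C\geq1$, $\varepsilon>0$ with the following property. Suppose that $|x|<\varepsilon$, that $0<\rho_1\leq\rho_2<\varepsilon$, and that $[\rho_1/C,C\rho_2]$ contains no scale at $x$ of a member of $\mathcal F$. Then:
\begin{enumerate}
\item every point of $Y(x,\rho_2)$ is joined in $Y(x,C\rho_2)$ to a point of $Y(x,\rho_1)$;
\item two points of $Y(x,\rho_1)$ which are joined in $Y(x,\rho_2)$ are joined in $Y(x,C\rho_1)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may shrink $\Omega$ freely. The statement remains true if we enlarge $\mathcal F$ and $C$ and decrease $\varepsilon$. Consequently we may apply Lemma \ref{cylinder}, or a case already proved, to radii which are fixed multiples of $\rho_1$ and $\rho_2$. We argue by induction on $N$. The cases $N=0$ and $\varphi^{-1}(0)=\emptyset$ are trivial.

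\smallskip
\textit{First case: $\dim Y<N$.} Let $F\neq0$ vanish on $\varphi(Y)$, and let $\Xi$ and $\kappa$ be given by Lemma \ref{cylinder}. For $\xi\in\Xi$ let $p_\xi$ be the orthogonal projection onto $\xi^\perp$. Since $F|_{\C\xi}\not\equiv0$, there is a neighborhood $Y_\xi$ of $\varphi^{-1}(0)$ on which $p_\xi\circ\varphi$ is a finite morphism to a neighborhood of $0$ in $\xi^\perp$. The induction hypothesis applies to these morphisms, with a common constant $C'$. Let $\mathcal F$ consist of $F$ and of the functions it provides, composed with the corresponding $p_\xi$.

Put $R=C'\rho_2/\kappa$, and choose $\xi$ satisfying \eqref{nozero} with $s_1=\rho_1/2$ and $s_2=R$. On $Y_\xi$ write $\varphi=x+v+\tau\xi$ with $v\in\xi^\perp$, and put $Y'(\rho)=\{|v|<\rho\}\subset Y_\xi$. We have $Y(x,\rho)\subset Y'(\rho)$ for small $\rho$. If $\rho_1/2\leq s\leq R$, then $|\tau|$ does not take the value $s$ on $Y'(\kappa s)$. Hence
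\begin{equation}\label{trapped}
\text{a path in $Y'(\kappa s)$ which starts in $\{|\tau|<s\}$ stays in $\{|\tau|<s\}$, and so in $Y(x,2s)$.}
\end{equation}

Let $y\in Y(x,\rho_2)$. By induction there is a path in $Y'(C'\rho_2)=Y'(\kappa R)$ from $y$ to a point $y'\in Y'(\kappa\rho_1/2)$. By \eqref{trapped} this path lies in $Y(x,2R)$, and $|\tau(y')|<R$. Then \eqref{nozero} forces $|\tau(y')|<\rho_1/2$, so $y'\in Y(x,\rho_1)$. This proves $(i)$.

Two points as in $(ii)$ are joined in $Y'(C'\rho_1)$ by induction. Applying \eqref{trapped} with $s=C'\rho_1/\kappa$, we see that they are joined in $Y(x,2C'\rho_1/\kappa)$.

\smallskip
\textit{Second case: $Y$ is normal of pure dimension $N$.} Let $\Delta\neq0$ be a function such that $\varphi$ is an unramified covering outside $H=\{\Delta=0\}$. Apply Lemma \ref{cylinder} to $\Delta$ and to radii $s_1\leq s_2$, and put
$$D(s)=\{x+v+\tau\xi\ :\ v\in\xi^\perp,\ |v|<\kappa s,\ |\tau|<s\}.$$
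We claim that $\pi_1(D(s_1)\setminus H)\longrightarrow\pi_1(D(s_2)\setminus H)$ is surjective. This is the Zariski--van Kampen argument. By \eqref{nozero}, $H\cap D(s_2)$ is finite over the ball $\{|v|<\kappa s_2\}$. Outside a proper analytic subset of this ball, $D(s_2)\setminus H$ is a locally trivial fibration by punctured discs, with a section $\tau=\tau_0$, where $|\tau_0|$ is close to $s_2$. So $\pi_1(D(s_2)\setminus H)$ is generated by the loops in a general fiber and the loops in the section. The latter are trivial, since the section extends over the ball. Choose the general fiber with $|v|<\kappa s_1$. By \eqref{nozero} all its punctures lie in $\{|\tau|<s_1\}$, and the claim follows.

Both $D(s_1)\setminus H$ and $D(s_2)\setminus H$ are connected. By the claim, the inclusion of their preimages under the covering $\varphi$ is a bijection on connected components. Removing a nowhere dense analytic subset from a normal space does not change the set of its components. Hence $\varphi^{-1}(D(s_1))\subset\varphi^{-1}(D(s_2))$ is also a bijection on components. Since $B(x,\kappa s)\subset D(s)\subset B(x,2s)$, we obtain $(i)$ from $(s_1,s_2)=(\rho_1/2,\rho_2/\kappa)$, and $(ii)$ from $(s_1,s_2)=(\rho_1/\kappa,\rho_2/\kappa)$.

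\smallskip
\textit{General case.} Let $Y_1$ be the union of the singular locus of $Y$ and of its components of dimension less than $N$. Let $\nu:Y_2\longrightarrow Y$ be the normalization of the union of the other components, and put $Y_3=\nu^{-1}(Y_1)$ and $S=Y_1\sqcup Y_2$. By the first two cases, the proposition holds for $S$ and $Y_3$, with a common family and a common constant $C'$. Since $S\longrightarrow Y$ is surjective, $(i)$ holds for $Y$.

The map $S\longrightarrow Y$ is also closed. Thus $Y$ is the topological quotient of $S$ obtained by identifying the two images $z$ and $\nu(z)$ of each $z\in Y_3$. Take two points as in $(ii)$, and lift them to points $z_0^+$ and $z_\infty^-$ of $S$. Then there are $z_1,\dots,z_l\in Y_3(x,\rho_2)$, whose two images in $S$ can be labeled $z_i^-,z_i^+$ in such a way that each of the pairs
$$(z_0^+,z_1^-),\ (z_1^+,z_2^-),\ \dots,\ (z_l^+,z_\infty^-)$$
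is joined in $S(x,\rho_2)$. Using $(i)$ for $Y_3$, move each $z_i$ into $Y_3(x,\rho_1)$. The pairs now lie in $S(x,\rho_1)$ and are joined in $S(x,C'\rho_2)$. By $(ii)$ for $S$, with radii $\rho_1$ and $C'\rho_2$, they are joined in $S(x,C'\rho_1)$. Projecting to $Y$ gives $(ii)$.
\end{proof}

\section{Monomialization of the inner distance}\label{section3}

Proposition \ref{gap} will show that at each point the inner distance is comparable to one of finitely many ratios of ideals. The next lemma replaces these by a single ratio.

\begin{lemm}\label{selection}
Let $(Y,0)$ be an analytic germ and let $\mathfrak c_1,\dots,\mathfrak c_s$ be ideals such that the union $\Sigma$ of their zero sets is nowhere dense. Let $h:Y\setminus\Sigma\longrightarrow(0,\infty)$ be continuous and bounded. Suppose that there is a constant $K$ such that, at each point of $Y\setminus\Sigma$ near $0$, $h$ is within a factor $K$ of one of the ratios $|\mathfrak c_i|/|\mathfrak c_j|$. Then there are ideals $I,J\subset\cO_{Y,0}$, whose zero sets lie in $\Sigma$, such that $h\asymp|I|/|J|$ on $Y\setminus\Sigma$ near $0$.
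\end{lemm}

\begin{proof}
Let $\mathfrak c$ be the product of all the ideals $\mathfrak c_i$ and $\mathfrak c_i\mathfrak c_j+\mathfrak c_k\mathfrak c_l$. Its zero set is $\Sigma$. Let $\pi:W\longrightarrow Y$ be the blowup of $\mathfrak c$, normalized along its exceptional divisor, and write $\mathfrak c\,\cO_W=\cO_W(-E)$. Every factor of $\mathfrak c$ is invertible on $W$. In a local ring, if two principal ideals have a principal sum, then one contains the other. Hence, near $w\in\pi^{-1}(0)$, the ratios $|\mathfrak c_i|/|\mathfrak c_j|$ are comparable to the moduli of meromorphic functions which are invertible outside $E$ and totally ordered by divisibility.

Keep one of these functions in each class modulo units, and number them $g_1,\dots,g_t$ so that each $g_{a+1}/g_a$ is holomorphic and vanishes at $w$. For some constant $K_1$ and every small neighborhood $U$ of $w$, the sets
$$\{K_1^{-1}|g_a|\leq h\circ\pi\leq K_1|g_a|\},\qquad a=1,\dots,t,$$
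are closed in $U\setminus E$ and cover it. If $U$ is small enough then $|g_{a+1}/g_a|<K_1^{-2}$ on $U$, so these sets are disjoint. Take $U$ connected. By Lemma \ref{connected}, one of the sets is the whole of $U\setminus E$. Thus $h\circ\pi\asymp|g|$ on $U\setminus E$ for a single $g=g_a$.

The constant $1$ is one of the ratios and $h$ is bounded, so $g$ is holomorphic. The functions $g$ obtained at nearby points have comparable moduli and one divides the other, so they differ by a unit. They therefore define an effective Cartier divisor $A$ near $\pi^{-1}(0)$, supported in $E$.

The sheaf $\cO_W(-E)$ is $\pi$-ample. For large $k$, the sheaf $\cO_W(-A-kE)$ is thus generated near $\pi^{-1}(0)$ by finitely many elements $f_1,\dots,f_r$ of $(\pi_*\cO_W)_0$. The coherent sheaf $\pi_*\cO_W/\cO_Y$ is supported in $\Sigma$, so its stalk at $0$ is killed by some power $\mathfrak c^{n}$. Put $I=\sum_i\mathfrak c^nf_i\subset\cO_{Y,0}$ and $J=\mathfrak c^{n+k}$. Then $|I|/|J|\asymp|g|$ near each point of the compact set $\pi^{-1}(0)$, and the lemma follows.
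\end{proof}

We can now prove Theorem \ref{thmA}, together with a truncated version which is needed in Section \ref{section6}. Let $\m$ be the maximal ideal of $\cO_{X\times X,0}$, and let $\mathfrak d$ be the ideal of the diagonal.

\begin{thm}\label{monomial}
Let $(X,0)\subset(\C^N,0)$ be a complex analytic germ.
\begin{enumerate}
\item The conclusion of Theorem \ref{thmA} holds, and one can require that $\mathfrak d\,\cO_W=\cO_W(-\sum_vm_vE_v)$ for some integers $m_v\geq0$.
\item For every integer $\ell\geq1$ there are an integer $q\geq1$ and ideals $I,J\subset\cO_{X\times X,0}$, each containing a power of $\m$, such that for $(x,y)\neq0$ near $0$,
$$\max\big(\din(x,y),|(x,y)|^{\ell}\big)^q\asymp\frac{|I|(x,y)}{|J|(x,y)}.$$
\end{enumerate}
\end{thm}

\begin{proof}
We treat both points at once. For $(i)$, let $Y$ be an irreducible component of $(X\times X,0)$, and put $\mathfrak b=0$ and $\theta=0$. For $(ii)$, put $Y=X\times X$, $\mathfrak b=\m^\ell$ and $\theta=|(x,y)|^\ell$. Let $\mathcal F$ and $C$ be given by Proposition \ref{gap} for the inclusion $X\subset\C^N$. To each $F\in\mathcal F$, of order $n$, attach the ideals of $\cO_{Y,0}$
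$$\mathfrak a_k=\sum_{i=k}^{n}\mathfrak b^{\,i-k}\big(\partial^{\mu}F(x)\ :\ |\mu|=i\big),\qquad0\leq k\leq n.$$
With the notation of Definition \ref{scale}, we have $|\mathfrak a_k|\asymp a_k'$, where $a_k'=\max_{k\leq i\leq n}a_i(x)\theta^{i-k}$. Here $\mathfrak b^0=(1)$ and $\theta^0=1$.

Let $(x,y)\in Y$ be close to $0$, with $\rho_*=\max(|x-y|,\theta)>0$. Write $\delta=\delta(x,y)$ and $D=\max(\delta,\theta)$, so that $D\geq\rho_*$. If $D\leq2C^2\rho_*$, then $D$ is comparable to $|\mathfrak d+\mathfrak b|$.

Otherwise $D=\delta>2C^2\rho_*$. Put $\rho_1=\delta/(2C)$ and $\rho_2=2\delta$. The points $x$ and $y$ lie in $X(x,\rho_1)$. They are joined in $X(x,\rho_2)$, but not in $X(x,C\rho_1)$. By Proposition \ref{gap}$(ii)$, some $F\in\mathcal F$ has a scale $s$ at $x$ with
$$\theta\leq\rho_*<\delta/(2C^2)\leq s\leq2C\delta.$$
Let $i<j$ be two indices which maximize $a_k(x)s^k$. Since $\theta\leq s$, we have $a_i'=a_i(x)>0$ and $a_j'=a_j(x)>0$. Hence $s^{j-i}=a_i'/a_j'$, and $D$ is comparable to $(|\mathfrak a_i|/|\mathfrak a_j|)^{1/(j-i)}$. In both cases the constants do not depend on $(x,y)$.

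Let $q$ be divisible by all the possible differences $j-i$. By Lemma \ref{delta}, the continuous function $h=\max(\din,\theta)^q$ is comparable to $D^q$. It therefore satisfies the hypothesis of Lemma \ref{selection}, where the $\mathfrak c_i$ are the unit ideal, $(\mathfrak d+\mathfrak b)^q$, and suitable powers of those $\mathfrak a_k$ which are nonzero on $Y$. We obtain $h\asymp|I|/|J|$ outside $\Sigma$.

In case $(ii)$ we have $\mathfrak a_k\supset\mathfrak b^{\,n-k}$. So $\Sigma=\{0\}$, and the proof is complete.

In case $(i)$, take a log resolution of $IJ\mathfrak d$ on each component $Y$, and let $W$ be their disjoint union. The required estimate holds on a dense open subset of $W$. The exponents are nonnegative because $\din$ is bounded, and the estimate extends to $W$ by continuity.
\end{proof}

\begin{exam}
Parametrize the cusp $X=\{y^2=x^3\}$ by $t\mapsto(t^2,t^3)$. Its length element is comparable to $|t|\,|\mathrm dt|$, so that
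$$\din\asymp|s-t|\max(|s|,|t|),\qquad\dout\asymp|s-t|\max\big(|s+t|,|s|^2\big).$$
On the blowup of the origin of the $(s,t)$-plane, $\din$ has exponent $2$ along the exceptional curve and exponent $1$ along the strict transform of the diagonal. The two distances are not comparable along $s=-t$.
\end{exam}

\section{A first application: Lipschitz normal embeddings}\label{section4}

Our goal here is Corollary \ref{corB}. Let $x\neq y$ be holomorphic arcs $(\C,0)\longrightarrow(X,0)$. After a ramified base change, the arc $(x,y)$ lifts to the resolution $W$ of Theorem \ref{monomial}. Hence there are positive rational numbers $\qin\leq\qout$ such that
$$\din(x(t),y(t))\asymp|t|^{\qin},\qquad\dout(x(t),y(t))\asymp|t|^{\qout}.$$

\begin{proof}[Proof of Points $(i)$ and $(ii)$ of Corollary \ref{corB}]
On $W$ we have $\din/\dout\asymp\prod_v|z_v|^{q_v-m_v}$, with $q_v\leq m_v$. Let $E'$ be the union of the $E_v$ such that $q_v<m_v$. The quotient is bounded near $w\in W$ if and only if $w\notin E'$. As $\pi$ is proper, $X$ is LNE at a point $p$ if and only if $(p,p)\notin\pi(E')$. The set $\pi(E')$ is analytic by Remmert's theorem, which proves $(i)$.

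If $(X,0)$ is not LNE, choose $w\in E'\cap\pi^{-1}(0)$ and an arc through $w$ not contained in $E$. Its image is a pair of arcs with $\qin<\qout$. The converse is clear, and $(ii)$ follows.
\end{proof}

For Point $(iii)$ we need to compute $\qin$ algebraically. Let $p$ be an integer with $0<p<\qout$, and let $\mathcal X$ be the germ at the origin of the closure of
$$\{(u,t)\in\C^N\times\C\ :\ t\neq0,\ x(t)+t^pu\in X\}.$$
The function $t$ has two sections on $\mathcal X$ through the origin, namely $u=0$ and $u=t^{-p}(y(t)-x(t))$. They lift uniquely to the normalization $\widetilde{\mathcal X}$ of $\mathcal X$ along $\{t=0\}$.

\begin{prop}\label{criterion}
We have $\qin>p$ if and only if the two lifted sections pass through the same point of $\widetilde{\mathcal X}$ at $t=0$.
\end{prop}

\begin{proof}
If $\qin>p$, the two sections are joined in the fiber over $t$ by a path whose length tends to $0$ with $t$. The preimage in $\widetilde{\mathcal X}$ of a small neighborhood of the origin is a disjoint union of neighborhoods of the points over the origin. The lifted path lies in one of them, so the lifted sections have the same limit.

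Conversely, suppose that they have the same limit, and let $0<\eta\ll\varepsilon\ll1$. By Lemma \ref{connected}, the two punctured sections lie in the same component of $\mathcal X\cap\overline{B}(0,\varepsilon)\cap\{0<|t|<\eta\}$. This set is a locally trivial fibration over the punctured disc \cite{Le}. So the components of a fiber which contain the two sections lie in the same orbit of the monodromy. A component containing a section is fixed by the monodromy, so the two components coincide. Thus $\delta(x(t),y(t))\leq\varepsilon|t|^p$ for small $t$. As $\varepsilon$ is arbitrarily small, Lemma \ref{delta} gives $\qin>p$.
\end{proof}

\begin{proof}[Proof of Point $(iii)$ of Corollary \ref{corB}]
Suppose that $(X,0)$ is not LNE, and take arcs $x,y$ with $\qin<\qout$. By \cite{Art} we can approximate them to any order by arcs in $X$ whose components are algebraic power series. By \eqref{holder}, a good enough approximation has the same $\qin$ and $\qout$. Replacing $t$ by a power, we may also assume that $p=\qin$ is an integer. The conjugate series $x^\sigma,y^\sigma$ are algebraic, hence convergent. They are arcs in $X^\sigma$, with the same $\qout$.

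Let $R=\cO_{\mathcal X,0}$. The points of $\widetilde{\mathcal X}$ over the origin are the maximal ideals of the integral closure of $R$ in $R[1/t]$. Since $R$ is excellent, forming this integral closure commutes with completion. So the condition of Proposition \ref{criterion} depends only on the $\C[[t]]$-algebra $\widehat R$ and on its two homomorphisms to $\C[[t]]$. Now $\widehat R$ is the quotient of $\C[[u,t]]$ by the $t$-saturation of the ideal generated by the $G(x(t)+t^pu)$, where $G$ runs over the equations of $X$. Applying $\sigma$ to the coefficients therefore carries these data to those of $(X^\sigma,x^\sigma,y^\sigma)$. Hence the conjugate arcs satisfy $\qin\leq p<\qout$, and $(X^\sigma,0)$ is not LNE. The converse follows by using $\sigma^{-1}$.
\end{proof}

\section{Moderately discontinuous cohomology and algebraic tubes}\label{section5}

From now on $X\subset\C^N$ is a closed algebraic set containing $0$, the distance $d$ is $\din$ or $\dout$, and $b\geq1$ is rational. Cohomology has rational coefficients. The letter $C$ stands for constants which do not depend on the small parameter $\eta$.

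\subsection{Moderately discontinuous cohomology}
By the normal embedding theorem of Birbrair and Mostowski \cite{BMo}, there is a semialgebraic map $e:(X,0)\longrightarrow(\R^M,0)$ such that $|e(x)-e(y)|\asymp d(x,y)$. For $d=\dout$ we may take the inclusion. In both cases $|e(x)|\asymp|x|$. Consider the horn neighborhoods
$$\mathcal N_\eta=\bigcup_{x\in X,\ 0<|x|<\eta}B\big(e(x),\eta|x|^b\big)\subset\R^M.$$

\begin{defi}\label{MD}
The \textbf{moderately discontinuous cohomology} of $(X,0,d)$ at rate $b$ is
$$H^k_b(X,d)=\varinjlim_{\eta\to0}H^k(\mathcal N_\eta).$$
\end{defi}

It is proved in \cite{FHPS} that moderately discontinuous homology is invariant under subanalytic bilipschitz maps, and that for the outer metric of a closed subanalytic germ it is the homology of its small punctured $b$-horn neighborhoods. Applied to $e(X)$, this says that $H^k_b(X,d)$ is dual to the group $MDH^b_k(X,0,d;\Q)$ of that paper. We use only Definition \ref{MD}.

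The balls being convex, we have the following principle.
\begin{equation}\label{segment}
\parbox{0.84\textwidth}{Two continuous maps to $\mathcal N_\eta$ are homotopic if, at each point, their values lie in a common ball $B(e(x),\eta|x|^b)$ with $x\in X$ and $0<|x|<\eta$.}
\end{equation}
The map $e$ induces $H^k_b(X,d)\longrightarrow H^k(L)$. Let $f:(X,0,d)\longrightarrow(X',0,d')$ be Lipschitz with $|f(x)|\asymp|x|$, and let $b'\leq b$. Any Lipschitz extension $\bar f:\R^M\longrightarrow\R^{M'}$ of $e'\circ f\circ e^{-1}$ sends $\mathcal N_\eta$ into $\mathcal N'_{C\eta}$, and so induces
$$f^*:H^k_{b'}(X',d')\longrightarrow H^k_b(X,d).$$
By \eqref{segment}, $f^*$ does not depend on the extension, and two maps with $d'(f(x),g(x))=o(|x|^{b'})$ satisfy $f^*=g^*$. Taking $f=\mathrm{id}$ shows that Definition \ref{MD} does not depend on $e$, and gives the maps of Theorem \ref{thmC}$(ii)$.

\subsection{Algebraic tubes}
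Varieties are allowed to be singular and reducible.

\begin{defi}
An \textbf{algebraic tube} is a triple $T=(V,\Phi,Z)$, where $\Phi:V\longrightarrow P$ is a morphism from a quasi-projective variety to a projective variety, and $Z\subset P$ is a closed subvariety. Its \textbf{members} are the sets $\Phi^{-1}(U)$, where $U$ is an open neighborhood of $Z$ in the classical topology. We put $H^k(T)=\varinjlim_UH^k(\Phi^{-1}(U))$. A \textbf{morphism of tubes} $g:T\longrightarrow T'$ is a morphism of varieties $V\longrightarrow V'$ such that the preimage of each member of $T'$ contains a member of $T$.
\end{defi}

We use Saito's theory \cite[\S4]{Sai} in the following form. The derived categories of mixed Hodge modules on complex algebraic varieties have functors $f_*$ and $f^*$, with adjunction and proper base change, which lift those of constructible sheaves. Over a point, mixed Hodge modules are graded-polarizable mixed Hodge structures.

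Since $Z$ is compact, $H^k(T)=H^k(Z,(R\Phi_*\Q_V)|_Z)$. This space is therefore a mixed Hodge structure. For the inclusion $X\setminus\{0\}\subset\mathbb P^N$ and $Z=\{0\}$, we recover the usual structure on $H^k(L)$, see \cite{DS}.

\begin{lemm}\label{tubemap}
A morphism of tubes $g:T\longrightarrow T'$ induces a morphism of mixed Hodge structures $g^*:H^k(T')\longrightarrow H^k(T)$.
\end{lemm}

\begin{proof}
Let $\Psi=(\Phi,\Phi'\circ g):V\longrightarrow P\times P'$ and $\mathcal K=R\Psi_*\Q_V$. By proper base change, $H^k(T)=H^k(Z\times P',\mathcal K)$. Adjunction and proper base change also give a morphism $H^k(T')\longrightarrow H^k(P\times Z',\mathcal K)$. We get morphisms of mixed Hodge structures
$$H^k(T')\longrightarrow H^k(P\times Z',\mathcal K)\longrightarrow H^k(Z\times Z',\mathcal K)\longleftarrow H^k(Z\times P',\mathcal K)=H^k(T).$$
The complex $\mathcal K$ is supported on the closure of $\Psi(V)$. If $\Psi(v_n)$ tends to $(z,z')$ with $z\in Z$, then $z'\in Z'$, because $g$ is a morphism of tubes. So the last arrow is an isomorphism. The space $H^k(Z\times Z',\mathcal K)$ is the limit of the cohomology of the sets $\Phi^{-1}(U)\cap(\Phi'\circ g)^{-1}(U')$, which shows that the resulting map is $g^*$.
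\end{proof}

In particular, replacing $V$ by a Zariski open subset which contains a member of $T$ does not change the mixed Hodge structure. So it is enough for $g$ to be defined on such a subset.

\section{Proof of Theorem \ref{thmC}}\label{section6}

The sets $\mathcal N_\eta$ are only semialgebraic. We compare them with tubes whose points are formal barycenters of nearby points of $X$. The weights are complex numbers, so that they range over a variety.

\subsection{The tubes of barycenters}
For $m\geq0$ consider the quasi-projective variety
$$V_m=\Big\{(x,\lambda)\in(\C^N\setminus\{0\})^{m+1}\times\C^{m+1}\ :\ \sum_{i=0}^m\lambda_i=1,\ \text{ and $x_i\in X$ whenever $\lambda_i\neq0$}\Big\}.$$
Put $r=\max_i|x_i|$, $\|\lambda\|=\sum_i|\lambda_i|$ and $p_i(\lambda)=|\lambda_i|/\|\lambda\|$. Let $T_{m,\eta}\subset V_m$ be the open set defined by the conditions
\begin{enumerate}[label=(\alph*)]
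\item $r<\eta$;
\item $|x_i-x_j|<\eta r^b$ for all $i,j$;
\item $d(x_i,x_j)<\eta r^b$ whenever $p_i(\lambda)\geq\eta$ and $p_j(\lambda)\geq\eta$.
\end{enumerate}
These sets decrease as $\eta\to0$. For small $\eta$, all the $|x_i|$ are comparable to $r$ on $T_{m,\eta}$.

\begin{prop}\label{algebraic}
There is an algebraic tube $T_m=(V_m,\Phi,Z)$ whose members are mutually cofinal with the sets $T_{m,\eta}$.
\end{prop}

\begin{proof}
Suppose that $d=\din$. Fix an integer $\ell>b$ and take $q,I,J$ as in Theorem \ref{monomial}$(ii)$. Passing to powers, we may assume that $qb$ is an integer. Since $I$ and $J$ contain powers of $\m$, they come from ideals of $\C[\C^N\times\C^N]$ which contain a power of the maximal ideal of the origin. Let $G$ and $H$ be finite systems of polynomials generating such lifts of $I$ and $J\m^{qb}$. Neither system has a common zero outside the origin.

Let $\Phi$ be the morphism from $V_m$ to a product of projective spaces whose components are
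$$[x:1],\qquad[\lambda],\qquad\big[(x_i-x_j)^q:x^{qb}\big],\qquad\big[G(x_i,x_j):H(x_i,x_j)\big]\qquad(0\leq i<j\leq m),$$
where powers are taken coordinate by coordinate. Define $Z$ by the vanishing of the first block of coordinates in the components of the first and third kinds, and of $\lambda_i\lambda_j$ times the first block in those of the fourth kind.

Both families of sets have countable bases. So it suffices to show that a sequence in $V_m$ eventually enters every member of the tube if and only if it eventually enters every $T_{m,\eta}$. The first property means that
$$r\longrightarrow0,\qquad\frac{|x_i-x_j|}{r^b}\longrightarrow0,\qquad p_ip_j\min\Big(1,\frac{|G(x_i,x_j)|}{|H(x_i,x_j)|}\Big)\longrightarrow0.$$
Assume the first two limits, so that $|(x_i,x_j)|\asymp r$. When $p_ip_j\neq0$, the points $x_i$ and $x_j$ lie in $X$, and Theorem \ref{monomial}$(ii)$ gives
$$\frac{|G(x_i,x_j)|}{|H(x_i,x_j)|}\asymp\max\Big(\frac{\din(x_i,x_j)}{r^b},\,r^{\ell-b}\Big)^q.$$
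As $r^{\ell-b}\to0$, the third limit holds if and only if, for every $\eta$, condition (c) is eventually satisfied.

If $d=\dout$, then (c) follows from (b), and we omit the components of the fourth kind.
\end{proof}

\subsection{Comparison with the horn neighborhoods}
Put $c=1/(2m+2)$ and
$$w_i(\lambda)=\frac{\max(p_i(\lambda)-c,0)}{\sum_j\max(p_j(\lambda)-c,0)}.$$
The denominator is at least $1/2$. So $w=(w_0,\dots,w_m)$ is continuous, $\sum_iw_i=1$ and $0\leq w_i\leq2p_i$. For small $\eta\leq c$ define a continuous map on $T_{m,\eta}$ by
$$\beta_m(x,\lambda)=\sum_{w_i\neq0}w_i(\lambda)\,e(x_i)\in\R^M.$$
By (c) we have
\begin{equation}\label{close}
|\beta_m(x,\lambda)-e(x_i)|\leq C\eta r^b\qquad\text{whenever }p_i(\lambda)\geq\eta.
\end{equation}
Hence $\beta_m$ sends $T_{m,\eta}$ into $\mathcal N_{C\eta}$, and induces $\beta_m^*:H^k_b(X,d)\longrightarrow H^k(T_m)$.

For $m\leq m'$, appending copies of some of the $x_i$ with weight zero defines a morphism of tubes $\iota:T_m\longrightarrow T_{m'}$. By \eqref{close} and \eqref{segment},
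\begin{equation}\label{compatible}
\iota^*\circ\beta_{m'}^*=\beta_m^*.
\end{equation}

\begin{prop}\label{retract}
If $m\geq M$, then $\beta_m^*$ is injective and its image is a mixed Hodge substructure of $H^k(T_m)$.
\end{prop}

\begin{proof}
We first construct a continuous map $\gamma:\mathcal N_\eta\longrightarrow T_{m,C\eta}$. Choose a locally finite triangulation of the open set $\mathcal N_\eta\subset\R^M$, so fine that the closed star of each vertex lies in one of the defining balls, and pass to its barycentric subdivision. Give each vertex $v$ the color $\dim\Delta\in\{0,\dots,M\}$, where $\Delta$ is the simplex of which it is the barycenter. Adjacent vertices have different colors. Choose $y_v\in X$, with $0<|y_v|<\eta$, such that the star of $v$ lies in $B(e(y_v),\eta|y_v|^b)$.

Let $t_v$ be the barycentric coordinates of $z\in\mathcal N_\eta$. For $0\leq i\leq m$ let $\tau_i$ be the sum of the $t_v$ over the vertices of color $i$. At most one term of this sum is nonzero. Put $\bar y=\sum_vt_vy_v\in\C^N$, and define $\gamma(z)=(x',\lambda')$ by
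$$\lambda'=w(\tau_0,\dots,\tau_m),\qquad x_i'=\bar y+\sum_{v\text{ of color }i}\min(1,t_v/c)\,(y_v-\bar y).$$
If $\lambda'_i\neq0$, then $t_v>c$ for a vertex $v$ of color $i$, and $x_i'=y_v\in X$. The points $y_v$ with $t_v>0$ satisfy $|y_v|\asymp|z|$ and $|e(y_v)-z|\leq C\eta|z|^b$. They are therefore at mutual distance at most $C\eta|z|^b$ for $d$, hence also for $\dout$. All the $x_i'$ lie in their convex hull. It follows that $\gamma(z)\in T_{m,C\eta}$.

The point $\beta_m(\gamma(z))$ is a convex combination of the $e(y_v)$ with $t_v>0$. By \eqref{segment}, $\beta_m\circ\gamma$ is homotopic to the inclusion $\mathcal N_\eta\subset\mathcal N_{C\eta}$. As this holds for all small $\eta$, the map $\beta_m^*$ is injective.

Now consider the two morphisms of tubes $\iota,\iota':T_m\longrightarrow T_{2m+1}$ given by
$$\iota(x,\lambda)=\big((x,x),(\lambda,0)\big),\qquad\iota'(x,\lambda)=\big((x,x),(0,\lambda)\big).$$
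We claim that $\iota$ and $\iota'\circ\gamma\circ\beta_m$ are homotopic as maps $T_{m,\eta}\longrightarrow T_{2m+1,C\eta}$. Write $(x',\lambda')=\gamma(\beta_m(x,\lambda))$ and $w=w(\lambda)$, and follow the four line segments
\begin{align*}
\big((x,x),(\lambda,0)\big)&\leadsto\big((x,x),(w,0)\big)\leadsto\big((x,x'),(w,0)\big)\\
&\leadsto\big((x,x'),(0,\lambda')\big)\leadsto\big((x',x'),(0,\lambda')\big).
\end{align*}
The weights always sum to $1$, and only points of weight zero move. By \eqref{close} and the construction of $\gamma$, all the points involved are at mutual outer distance at most $C\eta r^b$. So the path lies in $V_{2m+1}$, and it satisfies (a) and (b) with $C\eta$ in place of $\eta$.

It remains to check (c). On the last three segments, every point of nonzero weight has its image under $e$ within $C\eta r^b$ of $\beta_m(x,\lambda)$, which gives (c). On the first segment, put $\lambda^s=(1-s)\lambda+sw$ and $A=(1-s)\|\lambda\|+2s$. Then
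$$|\lambda_i^s|\leq A\,p_i(\lambda),\qquad\|\lambda^s\|\geq\max\big(1,(1-s)\|\lambda\|-s\big)\geq\max(1,A-3)\geq A/4.$$
Thus $p_i(\lambda^s)\geq4\eta$ implies $p_i(\lambda)\geq\eta$, and (c) holds with $4\eta$. This proves the claim.

By the claim, the image of $\iota^*:H^k(T_{2m+1})\longrightarrow H^k(T_m)$ is contained in the image of $\beta_m^*$. The reverse inclusion follows from \eqref{compatible}. The image of $\iota^*$ is a mixed Hodge substructure by Lemma \ref{tubemap}.
\end{proof}

\subsection{The mixed Hodge structure}

\begin{proof}[Proof of Theorem \ref{thmC}]
For $m\geq M$, Proposition \ref{retract} transports a mixed Hodge structure to $H^k_b(X,d)$. A bijective morphism of mixed Hodge structures is an isomorphism, so by \eqref{compatible} this structure does not depend on $m$. By \eqref{compatible} again, $\beta_m^*$ is then a morphism for every $m\geq0$. The tube $T_0$ consists of the punctured neighborhoods of $0$ in $X$, and $\beta_0=e$. This proves $(i)$.

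Let $f:\C^N\longrightarrow\C^{N'}$ be a polynomial map with $f(X)\subset X'$ and $|f(x)|\asymp|x|$ on $X$ near $0$. Let $b'\leq b$, and let $(d,d')$ be one of the pairs $(\din,\din)$, $(\din,\dout)$, $(\dout,\dout)$. Then $f$ is Lipschitz from $d$ to $d'$. For small $\eta$, the formula
$$g(x,\lambda)=\big((f(x_0),\dots,f(x_m)),\lambda\big)$$
sends $T_{m,\eta}$ into $T'_{m,C\eta}$. Indeed some $x_i$ lies in $X$, so by (b) all the $|f(x_j)|$ are comparable to $r$, and conditions (a), (b), (c) follow. Thus $g$ is a morphism of tubes, defined on the Zariski open set where no $f(x_j)$ vanishes.

By \eqref{close} and \eqref{segment}, the maps $\beta'_m\circ g$ and $\bar f\circ\beta_m$ are homotopic in $\mathcal N'_{C\eta}$. Hence
$$\beta_m^*\circ f^*=g^*\circ\beta_m'^{\,*}.$$
The right-hand side is a morphism of mixed Hodge structures, and for large $m$ the map $\beta_m^*$ is an isomorphism onto a substructure. So $f^*$ is a morphism. Taking $f=\mathrm{id}$ proves $(ii)$, and shows that the structure does not depend on $e$.

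Finally let $f$ be holomorphic, as in $(iii)$. By Artin's approximation theorem \cite{Art}, for every $n$ there are an affine \'etale neighborhood $u:(X'',0)\longrightarrow(X,0)$ and an algebraic morphism $f'':(X'',0)\longrightarrow(X',0)$ which agrees with $f\circ u$ to order $n$. For large $n$ we have $|f''(x)|\asymp|x|$, and \eqref{holder} gives $d(f''(x),f(u(x)))=o(|x|^b)$. Hence $u^*\circ f^*=f''^{\,*}$. Both $u^*$ and $f''^{\,*}$ are morphisms by the algebraic case, and $u^*$ is bijective because $u$ is an isomorphism of analytic germs. Therefore $f^*$ is a morphism.
\end{proof}

\begin{exam}\label{cone}
Let $X_0$ be the tangent cone of $(X,0)$, and take $d=\dout$ and $b=1$. Each of $X$ and $X_0$ lies at distance $o(|x|)$ from the other. So the horn neighborhoods of $X$, $X_0$ and $X\cup X_0$ are mutually cofinal, and they compute the cohomology of the link of $X_0$. Apply Theorem \ref{thmC} to the inclusions $X\subset X\cup X_0\supset X_0$. We find that $H^k_1(X,\dout)$ is the cohomology of the link of the tangent cone, with its usual mixed Hodge structure.
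\end{exam}

\begin{rema}
The vector spaces $H^k_b(X,d)$ are invariant under bilipschitz homeomorphisms, but their Hodge structures are not. The cones over smooth plane cubics are all bilipschitz equivalent, while by Example \ref{cone} the Hodge structure $H^1_1(X,\dout)$ determines the cubic up to isogeny.
\end{rema}

\section{Application to fast cycles}\label{section7}

We end with the restrictions which Theorem \ref{thmC} places on the Lipschitz geometry of a complex germ.

\begin{defi}
A class of $H_k(L,\Q)$ is \textbf{$b$-fast} for the distance $d$ if its image in $H_k(\mathcal N_\eta,\Q)$ is zero for every small $\eta$.
\end{defi}

For instance, let $k>0$ and suppose that a class has representatives in $X\cap\{|x|=r\}$ whose $d$-diameter is $o(r^b)$ as $r\to0$. These eventually lie in a single ball of $\mathcal N_\eta$, so the class is $b$-fast. This applies to the fast loops of \cite{BF,BNP}, with $b=1$.

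\begin{proof}[Proof of Corollary \ref{corD}]
The space of $b$-fast classes is the annihilator of the image of $H^k_b(X,d)\longrightarrow H^k(L)$. By Theorem \ref{thmC}$(i)$ it is a mixed Hodge substructure.

Suppose that $X$ is weighted homogeneous, of pure dimension $n$, with an isolated singularity. Then $X\setminus\{0\}$ is a Seifert $\C^*$-bundle over a projective orbifold $S$ of dimension $n-1$. By the Gysin sequence and the hard Lefschetz theorem, $H^k(L)$ is a quotient of $H^k(S)$ if $k<n$, and a substructure of $H^{k-1}(S)(-1)$ if $k\geq n$. It is thus pure of weight $k$ in the first case and of weight $k+1$ in the second. In the degrees of the statement, the $b$-fast classes therefore form a pure Hodge structure of odd weight. Such a structure has even dimension by Hodge symmetry.
\end{proof}

\begin{rema}
The same argument shows that if the Hodge structure $H_k(L,\Q)$ is irreducible, then at each rate either every class is fast or no nonzero class is.
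\end{rema}

\end{document}
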